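\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fU}{\mathfrak U}
\newcommand{\rH}{\mathrm H}
\newcommand{\pH}{{}^{\mathrm p}\mathrm H}
\newcommand{\He}{\mathsf H}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\FT}{FT}

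\title{Geometric monodromy -- semisimplicity without weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:Y\to X$ be a smooth proper morphism of smooth varieties over an algebraically closed field of characteristic $p>0$, and fix finitely many morphisms from $Y$ to smooth projective curves. Pull back arbitrary semisimple $\overline{\F}_\ell$-local systems of rank $\le r$ from these curves and let $L$ be their tensor product. We show that $\pi_1(X,x)$ acts semisimply on $\rH^*(Y_x,L)$ once $\ell$ exceeds a constant which is independent of the local systems. We deduce the decomposition theorem and the relative hard Lefschetz theorem, with the same uniformity, for these coefficients and for all rank one local systems on a smooth projective variety. For such local systems this is a version of Kashiwara's conjecture in characteristic $p$ with finite coefficients. The part usually played by Frobenius weights is taken by the least degree in which a Hecke eigensheaf has a nonzero $\Ext$ group with a sheaf of geometric origin.
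\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, let $C_1,\dots,C_m$ be smooth projective connected curves over $k$, and put $B=C_1\times\cdots\times C_m$. For a prime $\ell\ne p$ and an integer $r\ge1$, write $\cL_\ell(B,r)$ for the set of local systems
$$L=L_1\boxtimes\cdots\boxtimes L_m,$$
where $L_i$ is any semisimple $\overline{\F}_\ell$-local system of rank $\le r$ on $C_i$. If $m=0$, then $B$ is a point and $L=\overline{\F}_\ell$. If some $C_i$ has positive genus, then $\cL_\ell(B,r)$ is infinite for every $\ell$. Our main results are the following two theorems.

\begin{theorem}\label{Th:SS}
Let $X$ be a smooth connected variety over $k$ with a geometric point $x$, let $f:Y\to X$ be smooth and proper, and let $a:Y\to B$ be a morphism. There is a constant $\ell_0=\ell_0(f,a,r)$ such that $\pi_1(X,x)$ acts semisimply on $\rH^*(Y_x,a^*L)$ for every $\ell\ge\ell_0$ and every $L\in\cL_\ell(B,r)$.
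\end{theorem}

Call a complex \emph{semisimple} if it is a direct sum of shifts of simple perverse sheaves. All direct images are derived.

\begin{theorem}\label{Th:DT}
Let $Y$ be a smooth variety over $k$ with a morphism $a:Y\to B$. Let $g:Y\to Z$ be proper, let $h:Z\to X$ be projective, and let $\eta$ be the class of an $h$-ample line bundle. There is a constant $\ell_0=\ell_0(g,h,\eta,a,r)$ such that the following hold for every $\ell\ge\ell_0$ and every $L\in\cL_\ell(B,r)$.
\begin{itemize}
\item[(\ref{Th:DT}.1)] The complex $g_*a^*L$ is semisimple.
\item[(\ref{Th:DT}.2)] For every perverse direct summand $P$ of a shift of $g_*a^*L$ and every $j\ge0$, the morphism $\eta^j:\pH^{-j}(h_*P)\to\pH^j(h_*P)$ is an isomorphism.
\end{itemize}
\end{theorem}

In rank one the curves disappear from the statement.

\begin{corollary}\label{Cor:One}
If $Y$ is smooth, projective and connected, Theorem \ref{Th:DT} remains true with $a^*L$ replaced by $\chi\otimes a^*L$, where $\chi$ is any rank one $\overline{\F}_\ell$-local system on $Y$, and with $\ell_0$ independent of $\chi$.

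In particular, given an ample class $\eta$ on $Y$, there is $\ell_0(Y,\eta)$ such that for $\ell\ge\ell_0$ the pullback of $\eta$ satisfies hard Lefschetz on $\rH^*(Y',\F_\ell)$ for all abelian \'etale covers $Y'\to Y$ of degree prime to $\ell$.
\end{corollary}

Earlier results with finite coefficients concern one compatible system at a time.
\begin{itemize}
\item For $m=0$, Theorem \ref{Th:SS} is the theorem of Cadoret, Hui and Tamagawa \cite[Thm.~1.1]{CHT}, which we use. It was extended to the reductions of a given compatible system by B\"ockle, Gajda and Petersen \cite{BGP} and by Cadoret \cite{Ca}.
\item Hard Lefschetz for $\rH^*(Y,\F_\ell)$ and $\ell\gg0$ goes back to Gabber \cite{Gab}. An integral decomposition theorem for $\ell\gg0$ has been announced by Cadoret and Zheng \cite{CZ}, and the case $m=0$ of Theorem \ref{Th:DT} should be credited to them. We derive that case from \cite{CHT} in Section \ref{Sec:Red}.
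\end{itemize}

Kashiwara conjectured that the theorems of \cite{De80} and \cite{BBD} hold for all semisimple perverse sheaves on complex varieties, whether or not they are of geometric origin. This was proved analytically by Sabbah and Mochizuki \cite{Sa,Mo}, and by Drinfeld \cite{Dr} from a conjecture of de Jong, for which see \cite{Ga2}. In characteristic $p$, Esnault and Kerz proved hard Lefschetz for rank one $\overline{\Q}_\ell$-local systems \cite{EK1} and reduced the general $\overline{\Q}_\ell$-case to a density conjecture \cite[\S9]{EK2}.

The difficulty in Theorems \ref{Th:SS} and \ref{Th:DT} is that $\ell_0$ does not depend on $L$. Over $\mathbb C$, one can obtain such uniformity by spreading out over $\mathbb Z$, since local systems are representations of a finitely generated discrete group. No such group is at hand in characteristic $p$. Weights do not help directly either. When $k=\overline{\F}_p$, each $L$ descends to some finite field $\F_q$, but $q$ is unbounded and may be congruent to $1$ modulo $\ell$. Finally, the deformation arguments of \cite{Dr,EK1,EK2} concern points of characteristic $0$ of a deformation space, whereas our statements concern its closed point.

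As in \cite{CHT}, the proof goes through a statement about invariants.

\begin{theorem}\label{Th:Inv}
Let $T$ be a smooth connected affine curve, $t\in T(k)$ and $\pi=\pi_1(T,t)$. Let $f:Y\to T$ be smooth and projective and let $a:Y\to B$ be a morphism. For $\ell\ge\ell_0(f,a,r)$ and every $L\in\cL_\ell(B,r)$, the natural map
$$\rH^*(Y_t,a^*L)^{\pi}\longrightarrow\rH^*(Y_t,a^*L)_{\pi}$$
from invariants to coinvariants is injective.
\end{theorem}

Here is the idea. The geometric Langlands correspondence attaches to an irreducible $L$ a perverse sheaf $A$ on a moduli stack of vector bundles. Applying a Hecke functor to $A$ multiplies it by a cohomology group with coefficients in $L$. The Hecke functors themselves do not involve $L$, and they preserve sheaves of geometric origin. Let $\nu$ be the least integer such that $\Ext^\nu(A,Q)\ne0$ for some simple perverse sheaf $Q$ of geometric origin. By minimality, $\Ext^\nu(A,-)$ is left exact on perverse sheaves of geometric origin. This suffices to carry the equality of two kernels from constant coefficients, where it follows from the decomposition theorem, to coefficients in $L$. Since $\nu$ is bounded independently of $L$, only finitely many morphisms of varieties intervene, and these determine $\ell_0$.

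In rank one the Hecke functors are convolutions on a Jacobian. Convolution was used to study rank one twists by Kr\"amer and Weissauer \cite{KW}. Eigensheaves also enter Drinfeld's proof, in a different way, through de Jong's conjecture.

We do not treat arbitrary semisimple local systems of rank $\ge2$ on varieties of dimension $\ge2$, and we prove nothing about the semisimplicity of Frobenius.

The paper has two parts. Part I shows that Theorem \ref{Th:SS} implies Theorem \ref{Th:DT} and draws the consequences for constant coefficients. Part II proves Theorem \ref{Th:Inv} and then the other statements.

\section{Notation, conventions}

\subsection{}
A variety is a separated scheme of finite type over $k$. Put $\Lambda=\overline{\F}_\ell$, with $\ell\neq p$, and let $D(Z)$ be the derived category of locally bounded constructible $\Lambda$-complexes on $Z$. Tate twists are trivialized. A \emph{constituent} of a complex is a simple subquotient of one of its perverse cohomology sheaves. The stacks we use are smooth, locally of finite type and have affine diagonal; for sheaves on them see \cite{LO}.

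Throughout, ``for $\ell\gg0$'' refers to a bound which may depend on $r$ and on the varieties, morphisms and line bundles under discussion, but \emph{never on $L$}.

\subsection{}\label{Sub:Smooth}
Let $u$ be smooth of relative dimension $d$, with geometric fibers connected or empty. Then $u^*[d]$ takes a simple perverse sheaf to a simple one or to $0$. If $u$ is also surjective, $u^*[d]$ is fully faithful on perverse sheaves and its image is stable under subquotients. The largest subobject of a perverse sheaf $P$ in this image is $u^*[d]\,\pH^{-d}(u_*P)$. See \cite[4.2.5, 4.2.6]{BBD}.

\subsection{}\label{Sub:Trace}
We use two standard remarks on degrees prime to $\ell$.
\begin{itemize}
\item[(\ref{Sub:Trace}.1)] Let $\sigma:Y'\to Y$ be proper, surjective and generically finite of degree $\delta$, with $Y,Y'$ smooth and connected. For a local system $M$ on $Y$, the composite $M\to\sigma_*\sigma^*M\to M$ of adjunction and trace is $\delta$. Thus $M$ is a direct summand of $\sigma_*\sigma^*M$ if $\ell\nmid\delta$.
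\item[(\ref{Sub:Trace}.2)] A $\Lambda$-representation of a group is semisimple if its restriction to a subgroup of finite index prime to $\ell$ is semisimple. (Average a projector over the cosets.)
\end{itemize}

\bigskip
\begin{center}\textbf{PART I: THE DECOMPOSITION THEOREM}\end{center}

\section{Reduction of Theorem \ref{Th:DT} to Theorem \ref{Th:SS}}\label{Sec:Red}

\begin{proposition}\label{Prop:Red}
Fix $B$ and $r$. If Theorem \ref{Th:SS} holds for all smooth projective $f$ and all $a$, then Theorem \ref{Th:DT} holds.
\end{proposition}

The proof uses the Fourier transform to turn a perverse sheaf into a local system. For an approach to the decomposition theorem through cyclic covers, see \cite{Cyc}.

\subsection{A nonvanishing lemma}
Let $e=2$ if $p\ne2$ and $e=3$ if $p=2$. Let $\iota:\A^n\to\A^{2n}$ be the closed immersion $(x_i)\mapsto(x_i,x_i^e)$. Fix a nontrivial character $\psi:\F_p\to\Lambda^\times$, with Artin--Schreier sheaf $\cL_\psi$. The Fourier transform $\FT$ on $\A^{2n}$ is a t-exact equivalence, and its versions with and without compact supports agree \cite[\S2]{KLm}.

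Let $\kappa=k(s_1,t_1,\dots,s_n,t_n)$, let $\Omega$ be an algebraic closure of $\kappa$, and put $\varphi=\sum_i(s_ix_i+t_ix_i^e)$. For $K\in D(\A^n)$ set
$$\Phi(K)=R\Gamma_c(\A^n_\Omega,K\otimes\cL_\psi(\varphi)).$$
Up to shift this is the geometric generic stalk of $\FT(\iota_*K)$. Hence $\rH^j\Phi(K)=\Phi(\pH^jK)$.

\begin{lemma}\label{Lem:Nonzero}
If $K\ne0$, then $\Phi(K)\ne0$.
\end{lemma}

\begin{proof}
First let $n=1$. By exactness we may assume that $K$ is simple and perverse. The punctual case is clear, so let $K=\mathcal G[1]$ with $\mathcal G$ a middle extension sheaf of generic rank $\rho\ge1$.

All slopes at $\infty$ of $\mathcal G\otimes\cL_\psi(\varphi)$ are $\ge e$. Otherwise $M\otimes\cL_\psi(\varphi)$ has slope $<e$ for some irreducible wild inertia submodule $M$ of $\mathcal G$. Applying an automorphism of $\Omega$ over $k(s_1)$ with $t_1\mapsto t_1+1$, we find that $M\otimes\cL_\psi(\varphi+x^e)$ has slope $<e$ as well. Then $\cL_\psi(x^e)$ has slope $<e$, which is false. The Grothendieck--Ogg--Shafarevich formula now gives
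$$\chi_c(\A^1_\Omega,\mathcal G\otimes\cL_\psi(\varphi))\le\rho-e\rho<0.$$

For $n>1$, choose $y\in\A^{n-1}(k)$ such that $K|_{\A^1\times y}\ne0$. Over an algebraic closure of $k(s_1,t_1)$, the direct image with compact supports of $K\otimes\cL_\psi(s_1x_1+t_1x_1^e)$ on $\A^{n-1}$ has nonzero stalk at $y$. We conclude by induction on $n$, applied over this larger field.
\end{proof}

\subsection{Semisimplicity of the perverse cohomology}\label{Sub:Perv}
Assume the hypothesis of Proposition \ref{Prop:Red}. We show that each $P=\pH^j(g_*a^*L)$ is semisimple for $\ell\gg0$.

Semisimplicity of a perverse sheaf can be checked on a Zariski open cover. Indeed, the decomposition according to supports is canonical and so glues, and each piece is then an intermediate extension, whose semisimplicity is read at the generic point of its support. We may therefore assume $Z=\A^n$. By Lemma \ref{Lem:Nonzero}, all constituents of $\FT(\iota_*P)$ have full support, so $\FT(\iota_*P)$ is the intermediate extension of a local system on a dense open set. It thus suffices to prove that the $\Aut(\Omega/\kappa)$-module
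$$\Phi(P)=\rH^j_c(Y_\Omega,a^*L\otimes\cL_\psi(\varphi g))\xrightarrow{\ \sim\ }\rH^j(Y_\Omega,a^*L\otimes\cL_\psi(\varphi g))$$
is semisimple. The arrow is an isomorphism because the two Fourier transforms agree.

Let $Y'\to Y_\kappa$ be the \'etale cover $z^p-z=\varphi g$. Compactify $Y'$ so that the morphism to $B$ extends, and apply \cite[Thm.~4.1]{dJ} to each geometric component. We obtain a finite extension $\kappa'/\kappa$, a smooth projective $\kappa'$-scheme $\widetilde Y$ mapping to $B$, and an open subscheme $\widetilde Y^\circ$ which is, component by component, an alteration of $Y'_{\kappa'}$ over $B$. These data do not depend on $\ell$ or $L$. With coefficients in the pullbacks of $L$, the composite
$$\rH^j_c(Y'_\Omega)\to\rH^j_c(\widetilde Y^\circ_\Omega)\to\rH^j(\widetilde Y_\Omega)\to\rH^j(\widetilde Y^\circ_\Omega)\to\rH^j(Y'_\Omega)$$
is, on each component, the degree of the alteration times the map forgetting supports. For $\ell\gg0$ it is therefore injective on the direct summand $\Phi(P)$. So $\Phi(P)$ embeds in $\rH^j(\widetilde Y_\Omega)$, equivariantly for $\Aut(\Omega/\kappa')$.

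Now $\widetilde Y$ spreads out to a smooth projective family over a smooth variety with function field $\kappa'$. By hypothesis, $\rH^j(\widetilde Y_\Omega)$ is semisimple for $\ell\gg0$. The claim follows from (\ref{Sub:Trace}.2).

\subsection{Proof of (\ref{Th:DT}.2)}
This is the argument of \cite[5.4.10--5.4.15]{BBD}. We recall it to show that it is insensitive to the coefficients.

The assertion is local on $X$, and for $\ell\gg0$ we may replace $\eta$ by a fixed multiple. So assume that $Z\subset\PP^N\times X$ with $N\ge1$ and that $\eta$ is the hyperplane class. Only $1\le j\le N$ matters. We argue by induction on $j$, for all data at once.

Let $u:X_1=X\times\check\PP^N\to X$ be the projection and put $u^\dagger=u^*[N]$. Let $Z_1\subset Z\times\check\PP^N$ be the universal hyperplane section, with projection $h_1:Z_1\to X_1$. Let $P_1$ be the pullback of $P$ to $Z_1$, shifted by $N-1$. It is perverse, and is a summand of a shift of the direct image of $a^*L$ from the smooth variety $Y\times_ZZ_1$. By \S\ref{Sub:Perv}, $M=\pH^0(h_{1*}P_1)$ is semisimple for $\ell\gg0$.

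There is a triangle
$$N_!\to u^\dagger h_*P\to h_{1*}P_1[1]\to N_![1],$$
where $N_!$ is the direct image with compact supports from the complement of $Z_1$. This complement is affine over $X_1$, so $N_!$ lies in perverse degrees $\ge0$. Hence the restriction
$$u^\dagger\,\pH^{-j}(h_*P)\to\pH^{-j+1}(h_{1*}P_1)$$
is an isomorphism for $j\ge2$. For $j=1$ it is injective, with cokernel contained in $\pH^0N_!$. Dual statements hold for the Gysin morphism $\pH^{j-1}(h_{1*}P_1)\to u^\dagger\,\pH^j(h_*P)$. The composite of restriction, $\eta^{j-1}$ and Gysin is $u^\dagger\eta^j$. This gives the induction step for $j\ge2$.

Let $j=1$. The complement of $Z_1$ is an $\A^N$-bundle over $Z$, so $u_*N_!=h_*P[-N]$. For $Q$ perverse on $X$ we get
$$\Hom(u^\dagger Q,\pH^0N_!)=\Hom(Q,h_*P[-2N])=0,$$
since $h_*P$ lies in perverse degrees $\ge-N$. Thus $u^\dagger\,\pH^{-1}(h_*P)$ is the largest subobject of $M$ coming from $X$. Dually, $u^\dagger\,\pH^{1}(h_*P)$ is the largest such quotient. Since $M$ is semisimple, the first maps isomorphically onto the second.

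\subsection{Proof of (\ref{Th:DT}.1)}
By Chow's lemma, \cite[Thm.~4.1]{dJ} and (\ref{Sub:Trace}.1), we may assume that $Y$ is connected and $g$ is projective. Apply (\ref{Th:DT}.2) to the pair $(\mathrm{id}_Y,g)$. By Deligne's criterion \cite{De94}, $g_*a^*L$ is the direct sum of its shifted perverse cohomology sheaves. These are semisimple by \S\ref{Sub:Perv}. This proves Proposition \ref{Prop:Red}. \qed

\section{Constant coefficients}

\begin{fact}[{\cite[Thm.~1.1]{CHT}}]\label{Fact:CHT}
For $f:Y\to X$ smooth and proper over a smooth connected variety, the $\pi_1(X,x)$-module $\rH^*(Y_x,\F_\ell)$ is semisimple for $\ell\gg0$.
\end{fact}

Semisimplicity is preserved by extension of scalars to $\Lambda$, so Proposition \ref{Prop:Red} applies with $m=0$.

\begin{corollary}\label{Cor:Const}
If $g$ is a proper morphism from a smooth variety, then $g_*\Lambda$ is semisimple for $\ell\gg0$.
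\end{corollary}

A \emph{collection} on $Z$ assigns to each prime $\ell\ne p$ a set of objects of $D(Z)$. Call a collection on a variety $Z$ \emph{geometric} if there is one proper morphism $g:Z'\to Z$, with $Z'$ a smooth variety, such that for $\ell\gg0$ every constituent of every member is a constituent of $g_*\Lambda$. By Corollary \ref{Cor:Const}, these constituents are then direct summands of shifts of $g_*\Lambda$ for $\ell\gg0$. Since $Z'$ may be disconnected, a finite union of geometric collections is geometric.

\begin{lemma}\label{Lem:Geom}
The constant sheaves form a geometric collection. For a morphism $\gamma$ of varieties, the functors $\gamma^*,\gamma^!,\gamma_*,\gamma_!$ preserve geometric collections.
\end{lemma}

\begin{proof}
We first show that $\delta_!\Lambda$ is geometric for every morphism $\delta:V\to Z$, by induction on $\dim V$. By excision we may assume that $V$ is smooth and connected, and we may shrink it. By compactification and \cite[Thm.~4.1]{dJ} we may thus assume that there are a proper morphism $g:Z'\to Z$ with $Z'$ smooth and connected, and a dense open $V'\subset Z'$ which is finite and surjective over $V$, compatibly with the maps to $Z$. By (\ref{Sub:Trace}.1), $\delta_!\Lambda$ is a summand of $(g|_{V'})_!\Lambda$ for $\ell\gg0$. The latter fits in a triangle with $g_*\Lambda$ and $(g|_{Z'\setminus V'})_!\Lambda$, and the induction hypothesis applies to $Z'\setminus V'$.

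Now take a geometric collection, with its morphism $g$. For $\ell\gg0$ each member $K$ is a successive extension of summands of shifts of $g_*\Lambda$. The constituents of $\gamma^*K$ and $\gamma_!K$ therefore occur in $\gamma^*g_*\Lambda$ and $\gamma_!g_*\Lambda$ respectively. Both have the form $\delta_!\Lambda$. Finally, the set of constituents of $g_*\Lambda$ is stable under Verdier duality, which gives the other two functors.
\end{proof}

Call a collection on a stack geometric if its pullback along every smooth morphism from a variety is geometric. By Lemma \ref{Lem:Geom} and base change, this property is preserved by smooth pullback, by passage to perverse subquotients, and by $\gamma_*$ and $\gamma_!$ for $\gamma$ schematic, separated and of finite type. In particular it is preserved by intermediate extension from an open substack of finite type.

\bigskip
\begin{center}\textbf{PART II: SEMISIMPLICITY}\end{center}

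\section{Hecke eigensheaves}\label{Sec:Hecke}

\subsection{}
Let $C$ be a smooth projective connected curve and $\Bun_n$ the stack of rank $n$ vector bundles on $C$. The Hecke stack classifies triples $(c,M_0\subset M_1)$, where $c\in C$ and $M_1/M_0$ has length one and support $c$. The two morphisms $q_i:(c,M_0\subset M_1)\mapsto(c,M_i)$ to $C\times\Bun_n$ are $\PP^{n-1}$-bundles.

\begin{fact}[{\cite{FGV}, \cite{Ga1}, \cite[Thm.~3.5]{Ga2}}]\label{Fact:GL}
Let $L$ be an irreducible $\Lambda$-local system of rank $n$ on $C$, and assume $\ell>2n$. There is a cuspidal perverse sheaf $\Aut_L$ on $\Bun_n$, nonzero on every connected component, such that
$$q_{0*}q_1^*(\Lambda\boxtimes\Aut_L)[n-1]\simeq L\boxtimes\Aut_L.$$
\end{fact}

For $n=1$, the only case when $C$ has genus $\le1$, this is geometric class field theory. In \cite{Ga2} the ground field is any algebraically closed field, and the coefficient field is $\F((z))$ with $\F$ finite. Our $L$ is defined over such an $\F$. The sheaf $\Aut_L$ is built from $L$ by the six operations, intermediate extension and descent along a smooth morphism with connected fibers. All of these commute with the extension $\F\subset\F((z))$. So $\Aut_L$ is defined over $\F$, and an isomorphism as above exists over $\F$ by the Noether--Deuring theorem.

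Cuspidality is used only through the following consequence. The stalk of $\Aut_L$ vanishes at $M'\oplus M''$ whenever $M',M''\ne0$ and $\Ext^1(M',M'')=0$, because up to shift it is a stalk of a constant term. This covers all bundles having two consecutive Harder--Narasimhan slopes that differ by more than $2\,\mathrm{genus}(C)-2$. Hence, in each degree, $\Aut_L$ is the extension by zero of its restriction to an open substack of finite type which depends only on $C$, $n$ and the degree.

\subsection{}\label{Sub:Setup}
Fix integers $r_1,\dots,r_m\ge1$. For $d=0,1$ let $\Bun^d$ be the product of the stacks of bundles of rank $r_i$ and degree $d$ on $C_i$. Let $\cH$ be the product of the corresponding Hecke stacks, with its morphisms $q_d:\cH\to B\times\Bun^d$.

Let $\ell>2\max r_i$ and $L=L_1\boxtimes\cdots\boxtimes L_m$, with $L_i$ irreducible of rank $r_i$. Taking external products in Fact \ref{Fact:GL}, we obtain a nonzero perverse sheaf $A^0$ on $\Bun^0$ and a complex $A^1$ on $\Bun^1$ with
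$$q_{0*}q_1^*(\Lambda\boxtimes A^1)\simeq L\boxtimes A^0.$$
The sheaf $A^0$ is extended by zero from an open substack $U$ of finite type, independent of $\ell$ and $L$. Write $U$ as the quotient of a smooth connected variety $W$ by a product of general linear groups.

We add $W$ as a space of parameters, so that one test object will serve for all $L$. Put
$$\fS^d=W\times\Bun^d,\qquad j:\fU=W\times U\hookrightarrow\fS^0,$$
and let $\Gamma:W\to\fU$ be the graph of $W\to U$. It is an affine morphism. Given $L$, choose $w\in W(k)$ at which the stalk of $A^0$ is nonzero. Let $\delta_w$ be the skyscraper sheaf at $w$, and put
$$A=\delta_w\boxtimes A^0|_U\in D(\fU),\qquad A'=\delta_w\boxtimes A^1\in D(\fS^1).$$
The sheaf $A$ is perverse.

Keep the names $q_d$ after multiplying by $W$. For $E\in D(B)$ define
$$\He_E:D(\fS^1)\to D(\fS^0),\qquad \He_E(G)=\pr_{\fS^0*}\,q_{0*}q_1^*(E\boxtimes G).$$
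The projection formula gives an isomorphism, \emph{natural in $E$},
\begin{equation}\label{Eq:Eigen}
\He_E(A')\simeq R\Gamma(B,E\otimes L)\otimes j_!A.
\end{equation}

For a smooth variety $V$ over $B$, put $\cH_V=W\times(V\times_B\cH)$. The morphisms $\cH_V\to V\times\fS^d$ are fibrations in products of projective spaces. Let $s_d:\cH_V\to\fS^d$ be the projections. They are smooth, and they are projective if $V$ is.

\begin{lemma}\label{Lem:Dist}
There is an integer $c\ge0$, independent of $\ell$ and $L$, such that $\Ext^i(A,Q)\ne0$ for some $i\le c$ and some constituent $Q$ of $\Gamma_*\Lambda$.
\end{lemma}

\begin{proof}
The complex $\Gamma^*A$ is supported at $w$, with stalk $A^0_w$. As $A^0$ is perverse, this stalk is nonzero in a degree $b$ with $|b|$ bounded in terms of $W\to U$. Since $W$ is smooth,
$$\Ext^i(A,\Gamma_*\Lambda)=\Ext^i(\Gamma^*A,\Lambda)\ne0\quad\text{for }i=2\dim W-b.$$
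The perverse amplitude of $\Gamma_*\Lambda$ is bounded independently of $\ell$. The lemma follows by d\'evissage.
\end{proof}

\section{Proof of Theorem \ref{Th:Inv}}

Each $L\in\cL_\ell(B,r)$ is a direct sum of external products of irreducible local systems, with finitely many possible ranks. So we may fix $r_1,\dots,r_m$ and take $L$ as in \S\ref{Sub:Setup}. Put $F=Y_t$.

\subsection{Reformulation}\label{Sub:Reform}
Let $Z$ be a variety or a stack, $\pr:T\times Z\to Z$ the projection, and $\cK\in D(T\times Z)$. Tensoring $\cK$ with the restriction and Gysin morphisms $\Lambda_T\to\delta_t\to\Lambda_T[2]$ gives
\begin{equation}\label{Eq:AB}
\pr_*\cK\xrightarrow{\ \alpha\ }\cK|_{t\times Z}\xrightarrow{\ \beta\ }\pr_!\cK[2].
\end{equation}
If $Z$ is a point and $\cK$ is a local system with stalk $V$, then in degree $0$ this is $V^\pi\to V\to V_\pi$. As $T$ is an affine curve, $f_*a^*L$ is a direct sum of shifted local systems. So Theorem \ref{Th:Inv} says that, for $\cK=f_*a^*L$, the maps $\beta\alpha$ and $\alpha$ have the same kernel on cohomology.

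Let $K=(f,a)_*\Lambda\in D(T\times B)$, and write
$$E_1\xrightarrow{\ \alpha\ }E_2\xrightarrow{\ \beta\ }E_3$$
for the sequence \eqref{Eq:AB} attached to $K$. Since $B$ is proper and $L$ is lisse, applying $R\Gamma(B,-\otimes L)$ to it gives the sequence attached to $f_*a^*L$. We therefore have to prove, for $\ell\gg0$:
\begin{equation}\label{Eq:Goal}
\text{if }u\in\rH^i(B,E_1\otimes L)\text{ and }\beta\alpha u=0,\text{ then }\alpha u=0.
\end{equation}

\begin{lemma}\label{Lem:Ker}
Let $Z$ be a variety and let $\cK\in D(T\times Z)$ be semisimple and locally acyclic over $T$. Then $\pH^n(\beta\alpha)$ and $\pH^n(\alpha)$ have the same kernel for every $n$.
\end{lemma}

\begin{proof}
Local acyclicity passes to direct summands, so we may assume that $\cK=P$ is simple and perverse. Then $P|_{t\times Z}[-1]$ is perverse, being the shifted nearby cycles of $P$. So only $n=-1$ matters. By \S\ref{Sub:Smooth}, $\pH^{-1}(\pr_*P)=0$ unless $P=\Lambda[1]\boxtimes P_0$ with $P_0$ perverse on $Z$. In that case $\pH^{-1}(\alpha)$ and $\pH^{-1}(\beta)$ are both isomorphisms.
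\end{proof}

\subsection{Test sheaves}
Nothing in this subsection depends on $L$.

By proper base change, $E_2$ is the direct image of $\Lambda_F$. Hence $\He_{E_2}=s_{0*}s_1^*$, where $s_d:\cH_F\to\fS^d$. As $F$ is smooth and projective, this functor has the right adjoint
$$\mathsf R=s_{1*}s_0^!.$$
Up to a locally constant shift, $\mathsf R$ is a smooth pullback followed by a projective direct image.

For a simple perverse sheaf $Q$ on $\fU$, put
$$G_Q=\mathsf R(j_{!*}Q),\qquad K_b(Q)=\He_{E_b}(G_Q)|_{\fU}\quad(b=1,2,3).$$
Let $\cK_Q\in D(T\times\fU)$ be obtained by pulling back $G_Q$ to $\cH_Y$, pushing forward along the projective morphism $\cH_Y\to T\times\fS^0$, and restricting. Equivalently, it is obtained from $K\boxtimes G_Q$ by applying $q_{0*}q_1^*$ and integrating over $B$. By the K\"unneth formula and smooth and proper base change,
$$K_1(Q)\xrightarrow{\ \alpha\ }K_2(Q)\xrightarrow{\ \beta\ }K_3(Q)$$
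is the sequence \eqref{Eq:AB} attached to $\cK_Q$.

The morphism $\cH_Y\to T\times\fS^1$ is smooth, so the pullback of $G_Q$ to $\cH_Y$ is locally acyclic over $T$. By properness, so is $\cK_Q$.

Define collections $\cS_0\subset\cS_1\subset\cdots$ of simple perverse sheaves on $\fU$ as follows. The collection $\cS_0$ consists of the constituents of $\Gamma_*\Lambda$. The collection $\cS_{n+1}$ consists of $\cS_n$ together with the constituents of $K_1(Q),K_2(Q),K_3(Q)$ for $Q\in\cS_n$. By Lemma \ref{Lem:Geom} and the remarks after it, each $\cS_n$ is geometric.

\begin{lemma}\label{Lem:Test}
Fix $n$. For $\ell\gg0$ and all $Q\in\cS_n$, the morphisms
$$\alpha:\pH^0K_1(Q)\to\pH^0K_2(Q),\qquad \beta\alpha:\pH^0K_1(Q)\to\pH^0K_3(Q)$$
have the same kernel.
\end{lemma}

\begin{proof}
This can be checked on the smooth cover $Z=W\times W$ of $\fU$. By Lemma \ref{Lem:Ker}, it suffices to show that $\cK_Q|_{T\times Z}$ is semisimple. Put
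$$Z_1=Z\times_{\fS^0}\cH_Y\times_{\fS^1}\cH_F.$$
This is a variety, with a projective morphism $\phi:Z_1\to T\times Z$ and a smooth morphism $\theta:Z_1\to\cH_F\to\fS^0$. Up to shifts on the components of $Z_1$,
$$\cK_Q|_{T\times Z}=\phi_*\theta^*j_{!*}Q.$$

A geometric fiber of $Z_1\to Y\times F\times\fS^0$ parametrizes two successive modifications, the second landing in $U$, together with a lift to $W$. It is a torsor under a connected group over an open subset of an iterated projective bundle, so it is irreducible or empty. Hence, above each component of $Y\times F$, the geometric fibers of $\theta$ are connected or empty. By \S\ref{Sub:Smooth}, $\theta^*j_{!*}Q$ is semisimple.

For $Q\in\cS_n$ these complexes form a geometric collection on $Z_1$. So there is one proper morphism $g:Z'\to Z_1$ with $Z'$ smooth such that, for $\ell\gg0$, each of them is a direct sum of summands of shifts of $g_*\Lambda$. Then $\cK_Q|_{T\times Z}$ is a direct sum of summands of shifts of $(\phi g)_*\Lambda$. It is semisimple for $\ell\gg0$ by Corollary \ref{Cor:Const}.
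\end{proof}

Let $c$ be as in Lemma \ref{Lem:Dist}. Choose $\ell_0>\max(p,2r)$ such that Lemma \ref{Lem:Test} holds with $n=c$ for all $\ell\ge\ell_0$. From now on, fix $\ell\ge\ell_0$ and $L$.

\subsection{Leading terms}\label{Sub:Lead}
Put
$$\nu_n=\min\{\,i\ :\ \Ext^i(A,Q)\ne0\text{ for some }Q\in\cS_n\}.$$
Negative $\Ext$ groups between perverse sheaves vanish. With Lemma \ref{Lem:Dist}, this gives $c\ge\nu_0\ge\nu_1\ge\cdots\ge0$. So there is $n\le c$ with $\nu_n=\nu_{n+1}$. Call this value $\nu$.

Let $\mathcal P$ be the Serre category of perverse sheaves on $\fU$ whose constituents lie in $\cS_{n+1}$. The functors $\Ext^i(A,-)$ vanish on $\mathcal P$ for $i<\nu$. This has two consequences.
\begin{itemize}
\item[(\ref{Sub:Lead}.1)] The functor $\Ext^\nu(A,-)$ is left exact on $\mathcal P$.
\item[(\ref{Sub:Lead}.2)] Let $N$ be a bounded complex with perverse cohomology in $\mathcal P$. Then $\Ext^i(A,{}^{\mathrm p}\tau_{\ge1}N)=0$ for $i\le\nu$. Hence there is a map, functorial in $N$,
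$$\lambda:\Ext^\nu(A,N)\xleftarrow{\ \sim\ }\Ext^\nu(A,{}^{\mathrm p}\tau_{\le0}N)\longrightarrow\Ext^\nu(A,\pH^0N).$$
It is the identity when $N$ is perverse.
\end{itemize}

\subsection{End of the proof}
Suppose that \eqref{Eq:Goal} fails, so that $v=\alpha u\ne0$ and $\beta v=0$. Choose $Q\in\cS_n$ and a nonzero $\mu\in\Ext^\nu(A,Q)$. By adjunction we also regard $\mu$ as a morphism $j_!A\to j_{!*}Q[\nu]$.

By \eqref{Eq:Eigen}, a class $z\in\rH^i(B,E\otimes L)$ defines a morphism
$$\tilde z=z\otimes\mathrm{id}:j_!A\to\He_E(A'[i]),$$
naturally in $E$. Since $v\neq0$, the morphism $\tilde v$ has a retraction $\rho$. Let
$$\mu':A'[i]\to G_Q[\nu]$$
be adjoint to $\mu\rho:\He_{E_2}(A'[i])\to j_{!*}Q[\nu]$. Then $\mu\rho=\varepsilon\circ\He_{E_2}(\mu')$, where $\varepsilon:\He_{E_2}(G_Q)\to j_{!*}Q$ is the counit. Restrict to $\fU$ and put
$$y=\He_{E_1}(\mu')\circ\tilde u\in\Ext^\nu(A,K_1(Q)).$$
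Naturality in $E$ gives
$$\beta\alpha y=\He_{E_3}(\mu')\circ\widetilde{\beta v}=0,\qquad
\varepsilon\alpha y=\varepsilon\circ\He_{E_2}(\mu')\circ\tilde v=\mu\rho\tilde v=\mu.$$

The complexes $K_b(Q)$ and $Q$ have perverse cohomology in $\mathcal P$, so (\ref{Sub:Lead}.2) applies to them. The class $\lambda(y)\in\Ext^\nu(A,\pH^0K_1(Q))$ is killed by $\beta\alpha$. By (\ref{Sub:Lead}.1) it comes from $\Ext^\nu(A,\ker\pH^0(\beta\alpha))$. By Lemma \ref{Lem:Test} it is therefore killed by $\alpha$. It follows that
$$\mu=\lambda(\varepsilon\alpha y)=\pH^0(\varepsilon)\,\pH^0(\alpha)\,\lambda(y)=0.$$
This contradicts the choice of $\mu$ and proves Theorem \ref{Th:Inv}. \qed

\section{Proofs of Theorems \ref{Th:SS} and \ref{Th:DT} and of Corollary \ref{Cor:One}}

\subsection{Preliminary reductions}

\begin{lemma}\label{Lem:Betti}
For a smooth projective variety $F$ there is a constant $b(F)$ such that $\dim\rH^*(F,M)\le b(F)\operatorname{rank}M$ for every $\ell\neq p$ and every $\Lambda$-local system $M$ of constant rank on $F$.
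\end{lemma}

\begin{proof}
We may assume that $F$ is connected, and we use induction on its dimension. Weak Lefschetz and Poincar\'e duality bound all Betti numbers except the middle one by those of a smooth hyperplane section. The middle one is then bounded by Deligne's formula $\chi(F,M)=\chi(F)\operatorname{rank}M$; see \cite{Il1}.
\end{proof}

\begin{lemma}\label{Lem:Unip}
In the situation of Theorem \ref{Th:Inv}, there is a finite separable cover $T'\to T$ by a smooth connected curve with the following property. For $\ell\gg0$ and all $L\in\cL_\ell(B,r)$, the inertia groups at the points at infinity of $T'$ act unipotently on $\rH^*(Y_t,a^*L)$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the completion of $k(T)$ at a point at infinity. Choose a flat projective model of $Y_\kappa$ to which $a$ extends. By \cite[Thm.~6.5]{dJ}, over a finite extension $\kappa'$ each geometric component has an alteration with a projective strictly semistable model mapping to the chosen one.

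The pullback of $L$ is lisse on this semistable model. Its sheaves of nearby cycles are thus $L\otimes R^q\Psi\Lambda$, on which the inertia group of $\kappa'$ acts trivially \cite[\S3]{Il2}. So this group acts unipotently on the cohomology of the alteration. By (\ref{Sub:Trace}.1) it acts unipotently on $\rH^*(Y_{\bar\kappa},a^*L)$ for $\ell\gg0$.

By Krasner's lemma there is a finite Galois extension of $k(T)$ whose completions contain the separable parts of these finitely many fields $\kappa'$. Take for $T'$ the normalization of $T$ in it.
\end{proof}

\subsection{Proof of Theorem \ref{Th:SS} for projective $f$}\label{Sub:Proj}
We may assume $\dim X\ge1$. By Bertini's theorem, as in the first step of \cite[Lem.~4.3]{CHT}, there is a smooth connected affine curve $T$ over an algebraically closed extension of $k$, with a morphism to $X$, such that $\pi_1(T)\to\pi_1(X)$ is surjective. Such an extension does not change the fundamental groups of the $C_i$. So we may assume $X=T$. By Lemma \ref{Lem:Unip} and (\ref{Sub:Trace}.2), we may also assume that for $\ell\gg0$ the local monodromy is unipotent at each point of $\overline T\setminus T$, where $\overline T$ is the smooth compactification.

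Let $V=\rH^i(Y_t,a^*L)$ and let $V'\subset V$ be a $\pi$-submodule of dimension $n\ge1$. By Lemma \ref{Lem:Betti}, $n$ is bounded independently of $\ell$ and $L$. The character $\chi=\bigwedge^nV'$ is trivial on the inertia groups at infinity, so it defines a rank one local system on $\overline T$.

Let $Y^{[n]}$ be the $n$-fold fiber product of $Y$ over $T$. It maps to $B^n\times\overline T$, and
$$L^{\boxtimes n}\boxtimes\chi^{-1}\in\cL_\ell(B^n\times\overline T,r).$$
By the K\"unneth formula, $V^{\otimes n}\otimes\chi^{-1}$ is a direct summand of the cohomology of $Y^{[n]}_t$ with these coefficients. Apply Theorem \ref{Th:Inv} to the finitely many families $Y^{[n]}\to T$. For $\ell\gg0$, the invariants of $V^{\otimes n}\otimes\chi^{-1}$ inject into its coinvariants.

Embed $\bigwedge^nV$ in $V^{\otimes n}$ by antisymmetrization. By what precedes, the line $\bigwedge^nV'\subset V^{\otimes n}$ has a $\pi$-equivariant retraction, which restricts to $s:\bigwedge^nV\to\bigwedge^nV'$. As in \cite[Lem.~10.1]{CHT}, the map
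$$V\longrightarrow\Hom\bigl({\textstyle\bigwedge^{n-1}}V',{\textstyle\bigwedge^{n}}V'\bigr)\simeq V',\qquad z\longmapsto s(z\wedge-)$$
is a $\pi$-equivariant retraction of $V'\subset V$. Hence $V$ is semisimple. \qed

\subsection{Proof of Theorems \ref{Th:SS} and \ref{Th:DT}}
Theorem \ref{Th:DT} follows from \S\ref{Sub:Proj} and Proposition \ref{Prop:Red}. If $f$ is smooth and proper, the perverse cohomology sheaves of $f_*a^*L$ are shifts of the local systems $R^if_*a^*L$. So (\ref{Th:DT}.1) gives Theorem \ref{Th:SS} in general. \qed

\subsection{Proof of Corollary \ref{Cor:One}}
The homomorphism $\pi_1(Y)^{\mathrm{ab}}\to\pi_1(\Alb Y)$ is surjective with finite kernel \cite{KLa}. It splits, since its target is a torsion-free abelian profinite group. So there is one connected finite \'etale cover $Y_1\to Y$ on which every rank one local system $\chi$ on $Y$, for every $\ell$, becomes a pullback from $\Alb Y$.

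Choose a product $B'$ of smooth projective connected curves with a surjective morphism to $\Alb Y$. Every rank one local system on $B'$ lies in $\cL_\ell(B',1)$. Choose an integral closed subvariety of $Y_1\times_{\Alb Y}B'$ which is generically finite and surjective over $Y_1$, and let $Y_2$ be a smooth projective alteration of it. Let $\sigma:Y_2\to Y$ be the resulting morphism.

Then $\sigma^*(\chi\otimes a^*L)$ is the pullback of a member of $\cL_\ell(B\times B',r)$ along a fixed morphism $Y_2\to B\times B'$. By (\ref{Sub:Trace}.1), $g_*(\chi\otimes a^*L)$ is a direct summand of $(g\sigma)_*\sigma^*(\chi\otimes a^*L)$ when $\ell\nmid\deg\sigma$. The first assertion therefore follows from Theorem \ref{Th:DT} for $g\sigma$.

For the second, the direct image of $\Lambda$ under an abelian \'etale cover of degree prime to $\ell$ is a direct sum of rank one local systems. Apply the first assertion with $m=0$, $g=\mathrm{id}_Y$ and $X$ a point. \qed

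\end{document}
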